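# The loop category of a Nakajima variety and its quantum difference equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the quantum difference equation of an arbitrary Nakajima variety $X$, together with the dynamical groupoid of Okounkov and Smirnov, to derived categories. The lift is a category of sheaves on an algebraic loop space. Every alcove decomposes this category semiorthogonally into copies of $D^b\operatorname{Coh}X$. The dynamical operators are the matrices of the mutations between these decompositions, and line bundles act by the quantum difference operators. The decompositions exist for gauge theories with any connected reductive gauge group and any invariant potential, under the usual freeness and genericity assumptions.

## 1 Introduction

### 1.1 The dynamical groupoid

**1.1.1.** Let $X$ be a Nakajima variety, $D(X)$ its torus-equivariant bounded derived category, and $K(X)$ the Grothendieck group of $D(X)$. The K-theoretic counts of quasimaps $\mathbb P^1\dashrightarrow X$ satisfy a system
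$$\Psi(q^Lz)=\mathbf M_L(z)\,\Psi(z),\tag{1}$$
in which $z$ records the degree, $q$ rotates the domain, and $L$ is a tautological line bundle [Ok1]. Okounkov and Smirnov proved that
$$\mathbf M_L=\mathrm{const}\cdot L\,\mathbf B_{w_m}\cdots\mathbf B_{w_1}.\tag{2}$$
Here the $w_i$ are the walls of a periodic hyperplane arrangement met on the way from a distinguished alcove $\nabla$ to $\nabla-L$. The operators $\mathbf B_w(z)$ come from the quantum loop algebra of the quiver, and they form the *dynamical* action of the groupoid of the arrangement [OS, Theorem 9].

**1.1.2.** When $z$ is absent, the groupoid acts by derived equivalences [HLS]. A categorical lift of the dynamical action is posed as an open problem in [OS, §1.1.6]. This paper constructs one.

The most direct attempt fails. We have $\mathbf B_w=1+O(z)$, and a graded functor $\mathrm{id}\oplus zB_1\oplus\cdots$ with $B_1\ne0$ has no inverse. Unipotent matrices do arise, however, when one compares two semiorthogonal decompositions of a single category. The task is to find that category.

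### 1.2 The loop category

**1.2.1.** We construct a category $\mathcal Q$ of matrix factorizations on a loop space attached to $X$. It has autoequivalences $z^d$ (deck transformations), $q$ (the twist by the character of loop rotation) and $L$ (tensor product), with $Lz^d\cong q^{\langle L,d\rangle}z^dL$. For a slope $s$ in any alcove, we construct a fully faithful functor
$$\iota_s:D(X)\to\mathcal Q .$$
Theorem 5, the main theorem, asserts the following.

* The subcategories $z^dq^k\iota_sD(X)$, ordered by $k+\langle s,d\rangle$, form a complete semiorthogonal decomposition of $\mathcal Q$.
* The Grothendieck group of $\mathcal Q$, with the action of line bundles, is the difference module of the system (1).
* The decompositions for adjacent alcoves differ by a mutation. Its matrix is the transpose of $\mathbf B_w(z)$, up to a scalar series.

All the decompositions live in one category, so the dynamical braid relations hold automatically. On the level of functors $D(X)\to D(X)$, these relations become canonical filtrations (Theorem 3).

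**1.2.2.** The construction uses no quantum groups and applies beyond quivers. For every linear GIT quotient with free action on the semistable locus, Theorem 1 identifies the K-theory of the loop space with the module of descendent vertex functions. Theorems 2 and 3 give the decompositions and mutations for quotients of $N\oplus N^\vee\oplus\mathfrak g$. Theorem 4 shows that, before the potential is turned on, the categories for all generic stability conditions are completions of a single category.

**1.2.3.** Morphisms in the loop category are computed on the stack of Hecke modifications. We filter them by Schubert cells. The contribution of a coweight $\lambda$ has $q$-weights at least
$$\sum_{\beta\in N}\max(\langle\beta,\lambda\rangle,0).$$
This is the support function of the zonotope which defines the magic windows of [HLS], and semiorthogonality follows from this coincidence. One may view $\iota_s$ as a stable envelope for loop rotation, and $\mathbf B_w(z)$ as a wall $R$-matrix of the loop space.

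### 1.3 Earlier work

**1.3.1.** The idea that quantum differential equations come from the loop space is due to Givental [Gi]. It was developed for toric varieties in [Ir, AK]. For flag varieties, the K-theoretic version is due to Braverman and Finkelberg [BF] and to Kato [Ka]. Theorem 1 is an analog of these results.

Our Hecke stacks are those of Braverman, Finkelberg and Nakajima [BFN], and their coherent sheaf theory is due to Cautis and Williams [CW1, CW2]. Relations between Coulomb branches and vertex functions appear in [Zho, DKK].

**1.3.2.** The windows come from Špenko and Van den Bergh [SV] and from Halpern-Leistner and Sam [HLS]; see [BPT] for recent generalizations. Categorical stable envelopes in finite dimensions are a project of Halpern-Leistner, Maulik and Okounkov, announced in [HLS]. Our weight arguments follow the pattern of [Te, HL]. Wall-crossing formulas which hold up to a filtration occur for Landau–Ginzburg models in [KM].

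The principle that descendents satisfying a window condition reproduce relative insertions is due to Aganagic and Okounkov [AO, Ok2]. We use their rigidity argument in Section 5. Recent work on the wall operators includes the shuffle algebra construction of Zhu [Zhu] and the preprint [WC], which also uses windows. We have not been able to compare with [WC] in detail, and the K-theoretic consequences of our results may overlap with it.

### 1.4 Other directions

We do not compare $\mathcal Q$ with quantization in characteristic $p$. We also do not lift the formula of [OS] which expresses $\mathbf B_w$ through the ABRR equation. Our construction requires a GIT presentation.

## 2 Sheaves on the loop space

### 2.1 Arcs and their modifications

**2.1.1.** Let $G$ be a connected complex reductive group with maximal torus $H$, and let $\mathsf T$ be another torus. Let $V$ and $N$ be representations of $G\times\mathsf T$. For now, $N$ serves only to define a determinant twist.

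Fix a character $\theta$ such that $V^{ss}\neq\varnothing$ and $G$ acts freely on $V^{ss}$. Then $Y=V^{ss}/G$ is smooth, and it is projective over $\operatorname{Spec}\mathbb C[V]^G$. Put $\operatorname{Pic}=\operatorname{Hom}(G,\mathbb C^\times)$. Elements of the dual lattice are called *degrees*, and $|\lambda|$ denotes the degree of a cocharacter $\lambda$.

All sheaves are $\mathsf T$-equivariant and all functors are derived. Categories are stable $\infty$-categories, and $\operatorname{Hom}$ denotes the full complex of equivariant maps.

**2.1.2.** Put $O=\mathbb C[[t]]$ and $\mathbb K=\mathbb C((t))$. The torus $\mathbb C^\times_q$ rotates the disc, so that $t^n$ has $q$-weight $-n$. The stack of arcs is
$$\mathcal A=V_O/(G_O\rtimes\mathbb C^\times_q),$$
and $\mathrm{ev}:\mathcal A\to V/G$ is evaluation at $t=0$.

Choose finitely many semi-invariants $f_i$, of weights $m_i\theta$ with $m_i>0$, which cut out the unstable locus. Set
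$$\operatorname{ord}\gamma=\min_i\ \operatorname{val}f_i(\gamma)/m_i .$$
The loci $\{\operatorname{ord}<n\}$ are open and depend on a finite jet of $\gamma$. The locus $\{\operatorname{ord}=0\}$ is $\mathcal A^{ss}=J_\infty Y/\mathbb C_q^\times$, where $J_\infty Y$ is the arc space of $Y$.

**2.1.3.** Let $G_{\mathbb K}^d\subset G_{\mathbb K}$ be defined by the conditions $L(g)\in t^{\langle L,d\rangle}O^\times$ for all $L\in\operatorname{Pic}$. The group $G^0_{\mathbb K}$ has Lie algebra $\mathfrak g'_{\mathbb K}+\mathfrak g_O$, where $\mathfrak g'=[\mathfrak g,\mathfrak g]$. The quotient $\mathrm{Gr}^d=G^d_{\mathbb K}/G_O$ is ind-projective and formally smooth.

The Hecke stack $\mathcal R_d$ classifies triples
$$(\gamma_1,g,\gamma_2)\in V_O\times G_{\mathbb K}^d\times V_O,\qquad \gamma_1=g\gamma_2,$$
modulo $(G_O\times G_O)\rtimes\mathbb C_q^\times$. The equation is imposed in $V_{\mathbb K}$, in the derived sense. Both projections $\mathrm{pr}_1,\mathrm{pr}_2:\mathcal R_d\to\mathcal A$ are ind-proper.

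**Lemma 1.** *On $\mathcal R_d$ we have $\operatorname{ord}\gamma_1=\operatorname{ord}\gamma_2+\langle\theta,d\rangle$. Every geometric point $\gamma_1$ of finite order equals $g\gamma_2$ for some $g$ and some $\gamma_2$ of order $0$. In particular, finite orders are integers.*

*Proof.* The first claim follows from $f_i(g\gamma)=\theta(g)^{m_i}f_i(\gamma)$. An arc of finite order gives a map from the punctured disc to $Y$. It extends to the disc, because $Y$ is proper over $\operatorname{Spec}\mathbb C[V]^G$. Take for $\gamma_2$ a lift of this extension to the $G$-torsor $V^{ss}$. ∎

### 2.2 The categories

**2.2.1.** Consider a stack $\mathcal R_d$, or an iterated fibre product of such stacks over $\mathcal A$. It is an increasing union of derived stacks proper over $\mathcal A$. Each of these is a base change of a stack of finite type over a jet stack $V_{O/t^r}/(G_{O/t^r}\rtimes\mathbb C^\times_q)$. Coherent complexes come from a finite level $r$, and $\operatorname{IndCoh}$ is their ind-completion.

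We use the standard formalism for these categories. For an ind-proper map $f$, the functor $f_*$ preserves coherence and has a continuous right adjoint $f^!$. The functor $f^!$ satisfies base change and commutes with restriction to open substacks. See [GR] for finite type, and [CW1, CW2] for the present stacks.

**2.2.2.** For each degree $d$, map a copy of $\mathcal A$ to $V_{\mathbb K}/(G^0_{\mathbb K}\rtimes\mathbb C_q^\times)$ by $\gamma\mapsto t^\lambda\gamma$, where $|\lambda|=d$. We call this copy the *chart* $d$. The fibre product of the charts $d$ and $e$ is $\mathcal R_{e-d}$. Our loop space is the quotient of the disjoint union of the charts by this groupoid.

The groupoid carries the multiplicative line bundle
$$\mathcal D=\det(N_O/N')\otimes\det(gN_O/N')^{-1},$$
where $N'$ is any small enough lattice. Let $\mathcal C$ be the category of families $\mathcal F_d\in\operatorname{IndCoh}(\mathcal A)$ with homotopy coherent descent isomorphisms
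$$\mathrm{pr}_1^!\mathcal F_d\cong\mathcal D\otimes\mathrm{pr}_2^!\mathcal F_e\quad\text{on }\mathcal R_{e-d}.$$
Formally, one passes to the central extension of the loop group defined by $\mathcal D$. Then $\mathcal C$ is the limit of $\operatorname{IndCoh}$ over the Čech nerve, taken in central weight one.

By base change and [Lu, Theorem 4.7.5.2], the functor $p_d^!:\mathcal F\mapsto\mathcal F_d$ has a left adjoint $p_{d*}$, and
$$p_d^!\,p_{e*}M=\mathrm{pr}_{1*}\big(\mathcal D\otimes\mathrm{pr}_2^!M\big),\quad\text{computed on }\mathcal R_{e-d}.\tag{3}$$
The functors $p_d^!$ are continuous and jointly conservative. Hence the objects $p_{d*}M$, with $M$ coherent, are compact generators of $\mathcal C$. For $F\in D(V/G)$ we write
$$\langle F\rangle=p_{0*}\mathrm{ev}^*F .$$

**2.2.3.** Relabelling the charts gives autoequivalences $z^d$ with $z^dp_{e*}=p_{d+e\,*}$.

For $L\in\operatorname{Pic}$, the leading coefficient of $L(g)$ is a multiplicative isomorphism $\mathrm{pr}_1^*L\cong q^{\langle L,d\rangle}\mathrm{pr}_2^*L$ on $\mathcal R_d$. So the line bundles $q^{\langle L,d\rangle}L$ on the charts glue. Tensor product with the result is an autoequivalence $L$, and
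$$Lz^d\cong q^{\langle L,d\rangle}z^dL,\qquad L\langle F\rangle\cong\langle L\otimes F\rangle.\tag{4}$$

**2.2.4.** By Lemma 1, the functions $\operatorname{ord}+\langle\theta,d\rangle$ on the charts glue to a function $h$. For $n\in\mathbb Z$, define $\mathcal C_n$ in the same way as $\mathcal C$, using the open parts $\{h<n\}$ of the charts. Formula (3) holds there as well. Let $\mathcal C_n^c$ be the subcategory of compact objects. We keep the notation $\langle F\rangle$ for restrictions.

The restriction $j_m^*:\mathcal C_n\to\mathcal C_m$ has a continuous, fully faithful right adjoint. There is a triangle, computed chart by chart,
$$\Gamma_{\ge m}\mathcal F\to\mathcal F\to j_{m*}j_m^*\mathcal F .$$
An object $p_{d*}M$ is supported on $\{h\ge\langle\theta,d\rangle\}$.

**Lemma 2.** *Let $\mathcal F\in\mathcal C_n$. If $p_e^!\mathcal F=0$ whenever $\langle\theta,e\rangle\ge m$, then $\Gamma_{\ge m}\mathcal F=0$.*

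*Proof.* Fix a chart $d$, and let $Z=\{m\le h<n\}$ in it. By Lemma 1, $Z$ is the union of the images of the $\mathcal R_{e-d}$ with $\langle\theta,e\rangle\ge m$. The images of the finite pieces of these ind-stacks are constructible. The constructible topology is compact, so finitely many pieces cover $Z$.

We obtain a proper map $f$ with image $Z$ and $f^!\mathcal F_d=0$. Direct images of coherent complexes under $f$ generate the sheaves supported on $Z$, by [Ga, Proposition 8.1.2] applied at each finite level. Hence $\Gamma_Z\mathcal F_d=0$. ∎

**2.2.5.** A sheaf on $\mathcal A^{ss}$ is a graded module over $\mathcal O_{J_\infty Y}$. This is a nonnegatively graded algebra whose degree zero part is $\mathcal O_Y$. So a sheaf has $q$-weights $\ge j$ if and only if it is a colimit of sheaves $q^i\mathrm{ev}^*E$, with $i\ge j$ and $E\in D(Y)$.

For $\mathcal F\in\mathcal C_n$ and $\langle\theta,e\rangle<n$, define the *costalk*
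$$\sigma_e\mathcal F=(p_e^!\mathcal F)|_{\mathcal A^{ss}}.$$
Its component of weight $j$ is a complex of sheaves on $Y$, denoted $\sigma_{e,j}\mathcal F$.

### 2.3 The Schubert filtration

**2.3.1.** For a cocharacter $\lambda$ of $H$ and a representation $U$, put $U^\lambda=t^\lambda U_O$ and
$$A_\lambda^+(U)=U^\lambda/(U_O\cap U^\lambda),\qquad A_\lambda^-(U)=tU_O/(tU_O\cap U^\lambda).$$
Write $A^\pm_\lambda=A^\pm_\lambda(V)-A^\pm_\lambda(\mathfrak g)$ and $r_\lambda=\operatorname{rk}A_\lambda^+$.

The classical part of $\mathcal R_{|\lambda|}$ over the double coset of $t^\lambda$ is
$$S_\lambda=(V_O\cap V^\lambda)\big/\big((G_O\cap t^\lambda G_Ot^{-\lambda})\rtimes\mathbb C_q^\times\big).$$
The group in this quotient contains two loop rotations. One is $q_1$, the rotation of $\gamma_1$. The other is $q_2=\lambda(q)q_1$, the rotation of $\gamma_2$. Let $v$ have $H$-weight $\beta$, and put $m=\langle\beta,\lambda\rangle$. Then
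$$t^nv\ \text{ has $q_1$-weight } -n\ \text{ and $q_2$-weight } m-n.\tag{5}$$
Consequently the representations
$$\mathfrak n_\lambda=(\mathfrak g'_{\mathbb K}+\mathfrak g_O)/(\mathfrak g_O+\mathfrak g^\lambda),\qquad \mathfrak e_\lambda=V_{\mathbb K}/(V_O+V^\lambda)$$
have strictly positive weights, of finite multiplicity, for *both* rotations.

**Proposition 1.** *The sheaf $\mathcal D\otimes\mathrm{pr}_2^!M$ on $\mathcal R_d$ has an exhaustive, well-ordered, increasing filtration. Its quotients are the direct images from $S_\lambda$ of*
$$\mathrm{pr}_2^*M\otimes R_\lambda^{a,b}\,[-r_\lambda-b],\qquad R_\lambda^{a,b}=\mathcal D\otimes\det A^+_\lambda\otimes\operatorname{Sym}^a\mathfrak n_\lambda\otimes\Lambda^b\mathfrak e_\lambda,$$
*where $\lambda$ is dominant of degree $d$, and $a,b\ge0$.*

*Proof.* The map $\mathrm{pr}_2$ is an ind-closed embedding $i$ into a bundle of affine Grassmannians over $\mathcal A$, followed by the projection. Thus $\mathrm{pr}_2^!M=i^!(\omega_{\mathrm{Gr}}\boxtimes M)$.

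Filter $\omega_{\mathrm{Gr}}$ first by supports in closed unions of $G_O$-orbits. Then filter each quotient by the infinitesimal neighborhoods of its orbit $\mathrm{Gr}_\lambda$. The Grassmannian is formally smooth, and the normal bundle of the orbit is $\mathfrak n_\lambda$. So the quotients are the direct images of $\omega_{\mathrm{Gr}_\lambda}\otimes\operatorname{Sym}^a\mathfrak n_\lambda$; see [GR, Vol. II, Ch. 9].

By base change, it remains to treat the part of $\mathcal R_d$ over one orbit. This is the quotient of
$$\operatorname{colim}_c\ V_O\times_{t^{-c}V_O}V^\lambda$$
by the stabilizer of $t^\lambda$. The $c$-th term has classical part $V_O\cap V^\lambda$. Its structure sheaf has cohomology $\Lambda^b\mathfrak e_c^\vee$ in degree $-b$, where $\mathfrak e_c=t^{-c}V_O/(V_O+V^\lambda)$.

Write a sheaf on this term as $\mathcal Hom(\mathcal O,-)$, and use the Postnikov tower of $\mathcal O$. This gives a filtration whose quotients are the $!$-restriction of the sheaf to $S_\lambda$, tensored with $\Lambda^b\mathfrak e_c[-b]$. These filtrations are compatible as $c\to\infty$.

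Finally, $\mathrm{pr}_2:S_\lambda\to\mathcal A$ is a finitely presented map of pro-smooth stacks, with relative tangent complex of class $-A_\lambda^+$. Its $!$-pullback is therefore $\mathrm{pr}_2^*\otimes\det A^+_\lambda[-r_\lambda]$. ∎

**2.3.2.** Let $S_\lambda^{(i)}\subset S_\lambda$ be the open part where $\gamma_i(0)$ is stable, and let $\rho_i:S_\lambda^{(i)}\to Y\times B\mathbb C^\times_q$ be the evaluation of $\gamma_i$.

Let $V^{\lambda\le0}$ be the sum of the weight spaces with $\langle\beta,\lambda\rangle\le0$, and let $P_\lambda$ be the parabolic subgroup with Lie algebra $\mathfrak g^{\lambda\le0}$. There is a proper map
$$\pi_\lambda:\ Z_\lambda=(V^{\lambda\le0}\cap V^{ss})/P_\lambda\to Y .$$
We write $\mathsf\Lambda(U)=\sum(-1)^i\Lambda^iU$, and extend this multiplicatively to differences.

**Lemma 3.** *Let $R$ be the bundle on $S_\lambda$ associated with a representation whose $q_i$-weights are $\ge c$ and have finite multiplicities. Then $\rho_{i*}R$ has weights $\ge c$, and each weight component lies in $D(Y)$. For $i=1$ its class is*
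$$\pi_{\lambda*}\Big(R\cdot\mathsf\Lambda\big((A_\lambda^-)^\vee-(tV_O-t\mathfrak g_O)^\vee\big)\Big).$$

*Proof.* The two cases are exchanged by $g\mapsto g^{-1}$, so let $i=1$. Evaluation at $t=0$ factors $\rho_1$ through $Z_\lambda$. The fibre over $Z_\lambda$ is the quotient of an affine space, modelled on $tV_O\cap V^\lambda$, by a pro-unipotent group with Lie algebra $t\mathfrak g_O\cap\mathfrak g^\lambda$. The direct image along this fibre is computed by the Chevalley–Eilenberg complex
$$R\otimes\operatorname{Sym}(tV_O\cap V^\lambda)^\vee\otimes\Lambda^\bullet(t\mathfrak g_O\cap\mathfrak g^\lambda)^\vee .$$
By (5), the generators have positive weights of finite multiplicity. All the claims follow. ∎

**2.3.3.** The $\lambda$ with $Z_\lambda\ne\varnothing$ are the lattice points of a finite union of rational polyhedral cones. The Hilbert–Mumford criterion gives
$$Z_\lambda\neq\varnothing,\ \lambda\ne0\ \Longrightarrow\ \langle\theta,\lambda\rangle<0.\tag{6}$$
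So only finitely many such $\lambda$ satisfy $-\langle\theta,\lambda\rangle<n$. Combining (3), (6), Proposition 1 and Lemma 3 gives the following.

**Corollary 1.**

(a) *A compact object of $\mathcal C_n$ has finitely many nonzero costalks. Their weights are bounded below, and their weight components lie in $D(Y)$.*

(b) *If $e\ne d$ and $\langle\theta,e\rangle\le\langle\theta,d\rangle$, then $\sigma_ep_{d*}M=0$.*

(c) *If $M|_{\mathcal A^{ss}}$ has weights $\ge j$, then so does $\sigma_dp_{d*}M$. The unit map $M|_{\mathcal A^{ss}}\to\sigma_dp_{d*}M$ is an isomorphism in weight $j$.*

In (b) no $\lambda$ contributes. In (c) only $\lambda=0$ contributes, and in weight $j$ only $a=b=0$.

## 3 Costalks and quasimaps

### 3.1 Vertex functions

For an abelian group $R$, let $R((z))$ be the group of series $\sum a_dz^d$ with finitely many nonzero terms in each half-space $\langle\theta,d\rangle<n$.

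Consider stable quasimaps $\mathbb P^1\dashrightarrow Y$ which are nonsingular at $\infty$ [CKM]. The vertex function with descendent $f\in K(V/G)$ is
$$\mathsf V^Y(f)=\sum_ez^e\,\mathrm{ev}_{\infty*}\Big(\mathcal O^{\mathrm{vir}}\otimes\det R\Gamma(N(-\infty))^{-1}\otimes f|_0\Big).$$
The direct image is defined by $\mathbb C^\times_q$-localization.

A fixed quasimap is constant away from $0$. It is therefore a constant section $x\in V^{\lambda\le0}\cap V^{ss}$ of the trivial bundle, with the lattice at $0$ modified by $t^\lambda$. The fixed loci are thus the $Z_\lambda$, in degree $-|\lambda|$.

On $Z_\lambda$, the Čech complex gives
$$R\Gamma(U)=U^{\lambda\le0}+A^+_\lambda(U)-A_\lambda^-(U),\qquad\det R\Gamma(N(-\infty))^{-1}=\mathcal D.$$
The class $f|_0=f_\lambda$ is obtained from $f$ by multiplying each weight $\chi$ by $q^{-\langle\chi,\lambda\rangle}$. Hence
$$\mathsf V^Y(f)=\sum_{\lambda\text{ dominant}}z^{-|\lambda|}\,\pi_{\lambda*}\Big(f_\lambda\,\mathcal D\;\mathsf\Lambda\big((A_\lambda^-)^\vee-(A^+_\lambda)^\vee\big)\Big).\tag{7}$$

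### 3.2 K-theory of the loop space

Corollary 1(a) defines a map
$$\sigma=\sum_{e,j}z^eq^j[\sigma_{e,j}]:\ \varprojlim_nK_0(\mathcal C_n^c)\to K(Y)((q))((z)).$$
It commutes with $z^d$ and $q$. By the definition of $L$ in 2.2.3,
$$\sigma(L\mathcal F)(z)=L\cdot\sigma(\mathcal F)(q^Lz).\tag{8}$$
Put
$$\Phi=\mathsf\Lambda\big(V_{\mathbb K}/V_O-\mathfrak g'_{\mathbb K}/\mathfrak g'_O-(tV_O-t\mathfrak g_O)^\vee\big)\in1+qK(Y)[[q]].$$

**Theorem 1.** *The map $\sigma$ is injective, and the classes $z^dq^k\langle F\rangle$ span every $K_0(\mathcal C^c_n)$. Moreover,*
$$\sigma\langle F\rangle=\Phi\cdot\mathsf V^Y(F),$$
*where the vertex function is expanded at $q=0$.*

*Proof.* By Proposition 1 and Lemma 3, the contribution of $\lambda$ to $\sigma\langle F\rangle$ is
$$z^{-|\lambda|}\pi_{\lambda*}\Big(F_\lambda\,\mathcal D\,(-1)^{r_\lambda}\det A_\lambda^+\cdot\mathsf\Lambda\big(\mathfrak e_\lambda-\mathfrak n_\lambda+(A_\lambda^-)^\vee-(tV_O-t\mathfrak g_O)^\vee\big)\Big).$$
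We have
$$\mathfrak e_\lambda-\mathfrak n_\lambda=V_{\mathbb K}/V_O-\mathfrak g'_{\mathbb K}/\mathfrak g'_O-A_\lambda^+,\qquad(-1)^{r_\lambda}\det A^+_\lambda\cdot\mathsf\Lambda(-A^+_\lambda)=\mathsf\Lambda\big(-(A_\lambda^+)^\vee\big).$$
Comparison with (7) proves the formula.

Let $\mathcal C_{[m,n)}\subset\mathcal C_n$ consist of the objects supported on $\{h\ge m\}$. By Lemma 2, it is generated by the compact objects $p_{e*}M$ with $\langle\theta,e\rangle\ge m$. The localization theorem [Ne] gives an exact sequence
$$K_0(\mathcal C^c_{[n,n+1)})\to K_0(\mathcal C^c_{[m,n+1)})\to K_0(\mathcal C^c_{[m,n)}).$$

By Corollary 1(b,c), the subcategories $q^kp_{e*}\mathrm{ev}^*D(Y)$ with $\langle\theta,e\rangle=n$ are copies of $D(Y)$. They form a semiorthogonal decomposition of $\mathcal C^c_{[n,n+1)}$. So the first group is $\bigoplus_ez^eK(Y)[q^{\pm1}]$. It is spanned by classes $z^eq^k\langle F\rangle$, and $\sigma$ acts on it as multiplication by $\Phi$, which is injective.

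Induction on $n$ now proves spanning and injectivity for $\mathcal C^c_{[m,n)}$. Every compact object of $\mathcal C_n$ lies in one of these subcategories. ∎

## 4 Semiorthogonal decompositions

### 4.1 Windows

**4.1.1.** From now on we make two more assumptions:

* $V\cong N\oplus N^\vee\oplus\mathfrak g$ as a $G$-module, up to trivial summands;
* $\theta$ lies in no proper subspace spanned by $H$-weights of $V$.

The weights of $N$ span. Indeed, otherwise a normal subgroup of positive dimension would act on $V$ only through its adjoint representation, and the action on $V^{ss}$ would not be free. Hence the zonotope
$$\Pi=\sum_{\beta\in N}[0,\beta]$$
has full dimension. For $s\in\operatorname{Pic}\otimes\mathbb R$, let $\mathbb W_s\subset D(V/G)$ be the thick subcategory generated by the bundles $\mathcal O\otimes U$ with all $H$-weights of $U$ in $\Pi-s$.

Fix a finite set of degrees $\alpha$ with $\langle\theta,\alpha\rangle\ne0$ which contains the degrees of the primitive normals to the facets of $\Pi$. The hyperplanes $\langle s,\alpha\rangle\in\mathbb Z$ are the *walls*, and the components of their complement are the *alcoves*.

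If $s$ lies in an alcove, all lattice points of $\Pi-s$ are interior, and $\mathbb W_s$ depends only on the alcove. We have $\mathbb W_s\subset\mathbb W_{s_0}$ for every $s_0$ in the closure of the alcove.

**4.1.2.** We use the following result of Halpern-Leistner and Sam [HLS, Theorem 3.2]:
$$\text{for $s$ in an alcove, the restriction }\mathbb W_s\to D(Y)\text{ is an equivalence.}\tag{9}$$
Their polytope $\overline\nabla$ is $\Pi-\frac12\det N$. The $\mathsf T$-equivariant form follows by taking weight spaces. We define $\iota_s$ as the inverse of (9), followed by $F\mapsto\langle F\rangle$.

### 4.2 Two vanishing statements

**4.2.1.** Define the *energy* $\varepsilon_s(d,k)=k+\langle s,d\rangle$.

**Lemma 4.** *Let $s$ be arbitrary, and let $U$ have weights in $\Pi-s$. Then the $q_1$-weights of $\mathrm{pr}_2^*U\otimes R^{a,b}_\lambda$ and the $q_2$-weights of $\mathrm{pr}_1^*U^\vee\otimes R_\lambda^{a,b}$ are at least $\langle s,\lambda\rangle$. The inequalities are strict if $\lambda\ne0$ and $s$ lies in an alcove.*

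*Proof.* In the sums below, $\beta$ runs over the weights of $N$, and $m=\langle\beta,\lambda\rangle$. By (5), the two lines in $R_\lambda^{a,b}$ have the following weights.

| | $q_1$-weight | $H$-weight |
|---|---|---|
| $\det A_\lambda^+$ | $\sum\tfrac12(m^2+\lvert m\rvert)$ | $-\sum m\beta$ |
| $\mathcal D$ | $-\sum\tfrac12(m^2-m)$ | $\sum m\beta$ |

The $H$-weights cancel. So $\mathcal D\otimes\det A^+_\lambda$ has the same weight for $q_1$ and $q_2$, namely
$$\sum\max(m,0)=\max_{\Pi}\langle\,\cdot\,,\lambda\rangle .$$
The other factors of $R^{a,b}_\lambda$ have nonnegative weights. In both cases, a weight $\chi$ of $U$ contributes $-\langle\chi,\lambda\rangle$. It remains to use $\chi+s\in\Pi$, and the fact that $\chi+s$ is interior when $s$ lies in an alcove. ∎

**Proposition 2.** *Let $F\in\mathbb W_s$. Then $\sigma_{0,0}\langle F\rangle=F|_Y$, and $\sigma_{e,j}\langle F\rangle=0$ when $\varepsilon_s(e,j)<0$. If $s$ lies in an alcove, the vanishing also holds when $\varepsilon_s(e,j)=0$ and $e\ne0$.*

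*Proof.* The costalk $\sigma_e$ receives contributions from the $\lambda$ of degree $-e$. By Lemmas 3 and 4 for $i=1$, their weights are at least $-\langle s,e\rangle$, with strict inequality in the last case. The first claim is Corollary 1(c). ∎

**4.2.2.** The other rotation gives a complementary statement.

**Proposition 3.** *Let $s$ be arbitrary, $F\in\mathbb W_s$ and $\mathcal F\in\mathcal C_n$. Suppose that $\sigma_{e,j}\mathcal F=0$ whenever $\varepsilon_s(e,j)\le0$. Then $\operatorname{Hom}(\langle F\rangle,\mathcal F)=0$.*

*Proof.* We may take $F=\mathcal O\otimes U$. The object $\langle F\rangle$ vanishes on $\{h<0\}$. By the triangles of 2.2.4, it suffices to show that
$$\operatorname{Hom}_{\mathcal C_{m+1}}(\langle F\rangle,\Gamma_{\ge m}\mathcal F)=0\qquad\text{for }0\le m<n .$$

In $\mathcal C_{m+1}$, each chart $e$ with $\langle\theta,e\rangle=m$ is a copy of $\mathcal A^{ss}$. Let $p$ be the union of these charts. The augmentation
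$$\operatorname{colim}\,(p_*p^!)^{\bullet+1}\mathcal F\to\Gamma_{\ge m}\mathcal F$$
of the bar construction becomes an isomorphism after applying $p^!$. Both sides are supported on $\{h\geq m\}$, so it is an isomorphism by Lemma 2.

By Corollary 1(b,c), the functor $p^!p_*$ does not mix the charts and does not lower weights. So $\Gamma_{\ge m}\mathcal F$ is built by colimits from objects $p_{e*}(q^j\mathrm{ev}^*E)$ with $E\in D(Y)$ and $\varepsilon_s(e,j)>0$. Since $\langle F\rangle$ is compact, it is enough to treat one such object.

By (3) and Proposition 1, the complex $\operatorname{Hom}(\langle F\rangle,p_{e*}(q^j\mathrm{ev}^*E))$ has an exhaustive filtration. Its quotients are shifts of the invariant parts of
$$R\Gamma\Big(Y,\ q^jE\otimes\rho_{2*}\big(\mathrm{pr}_1^*U^\vee\otimes R_\lambda^{a,b}\big)\Big),\qquad|\lambda|=e .$$
By Lemmas 3 and 4 for $i=2$, all $q$-weights here are at least $j+\langle s,e\rangle>0$. So there are no invariants. ∎

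Propositions 2 and 3 show that, for arbitrary $s$ and for $F,F'\in\mathbb W_s$,
$$\operatorname{Hom}\big(z^dq^k\langle F\rangle,\ z^{d'}q^{k'}\langle F'\rangle\big)=0\quad\text{if }\ \varepsilon_s(d,k)<\varepsilon_s(d',k').\tag{10}$$
This holds in every $\mathcal C_n$.

### 4.3 The decomposition

**Theorem 2.** *Let $s$ be a point of an alcove for which $\varepsilon_s$ is injective. For $\langle\theta,d\rangle<n$ and $k\in\mathbb Z$, the functors*
$$z^dq^k\iota_s:D(Y)\to\mathcal C_n^c$$
*are fully faithful. Their images, ordered by energy as in (10), form a semiorthogonal decomposition of $\mathcal C_n^c$ in which every object has finitely many nonzero components. The component functors $\operatorname{gr}^s_{d,k}:\mathcal C^c_n\to D(Y)$ depend only on the alcove.*

*Proof. Full faithfulness.* We may assume $d=0$, $k=0$ and $n\ge1$. Let $F,F'\in\mathbb W_s$. By the strict part of Proposition 2, Proposition 3 applies to $\Gamma_{\ge1}\langle F'\rangle$. Hence
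$$\operatorname{Hom}_{\mathcal C_n}(\langle F\rangle,\langle F'\rangle)=\operatorname{Hom}_{\mathcal C_1}(\langle F\rangle,\langle F'\rangle)=\operatorname{Hom}_Y(F|_Y,\sigma_{0,0}\langle F'\rangle)=\operatorname{Hom}_Y(F|_Y,F'|_Y).$$

*Generation.* Let $\mathcal F\in\mathcal C_n$ be right orthogonal to all the images. We prove $p_d^!\mathcal F=0$ by descending induction on $\langle\theta,d\rangle$. For $\langle\theta,d\rangle\ge n$ the chart is empty.

In general, the inductive hypothesis and Lemma 2 give $\Gamma_{\ge\langle\theta,d\rangle+1}\mathcal F=0$. So $p_d^!\mathcal F$ is the direct image of $\sigma_d\mathcal F$ from the open substack $\mathcal A^{ss}$. For $F\in\mathbb W_s$ we get
$$0=\operatorname{Hom}(z^dq^k\langle F\rangle,\mathcal F)=\operatorname{Hom}_Y(F|_Y,\sigma_{d,k}\mathcal F).$$
By (9), all $\sigma_{d,k}\mathcal F$ vanish, and so $p_d^!\mathcal F=0$.

Thus the images generate $\mathcal C_n^c$ as a thick subcategory. They are semiorthogonal and idempotent complete, so their triangulated hull is already thick.

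*Independence of $s$.* On a finite set of indices, the orders given by two points of one alcove differ by a sequence of transpositions of neighbors. Only pairs which are ordered oppositely need to be transposed. By (10), such pairs are orthogonal in both directions, so the components do not change. ∎

**Remark.** An object has components only in energies $>a$ if and only if its costalks $\sigma_{e,j}$ vanish for $\varepsilon_s(e,j)\le a$. One direction is Proposition 2. For the other, the lowest component maps nontrivially to the object, and Proposition 3 applies. So the filtration by energy is defined by a weight condition along the fixed loci of loop rotation, as for a stable envelope.

### 4.4 Potentials

**4.4.1.** Let $W$ be a $G$-invariant function on $V$ which is an eigenvector of $\mathsf T$. The function $\operatorname{Res}W(\gamma)\,dt/t$ on $V_{\mathbb K}$ is invariant under $G_{\mathbb K}\rtimes\mathbb C_q^\times$, and on each chart it equals $W(\gamma(0))$. So the categories $\mathcal C_n^c$ are linear over $D(\mathbb A^1)$, and so are the functors $z^d,q,L,\iota_s,\sigma_{e,j}$.

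Let $\mathcal O_0\in D(\mathbb A^1)$ be the structure sheaf of the origin. For a linear category $\mathcal E$, define $\operatorname{MF}(\mathcal E)$ as the category of $\mathcal O_0$-modules in $\mathcal E$, modulo the thick subcategory generated by the free modules. In particular, $\operatorname{MF}(D(Y))$ is the equivariant singularity category of $W^{-1}(0)\subset Y$.

A linear semiorthogonal decomposition of $\mathcal E$ induces one of $\operatorname{MF}(\mathcal E)$. Indeed, its projection functors are linear, so they act on modules and preserve free modules. Maps between modules $\mathcal F,\mathcal F'$ are computed by the bar complex from the complexes $\operatorname{Hom}_{\mathcal E}(\mathcal O_0^{\otimes i}\otimes\mathcal F,\mathcal F')$, so semiorthogonality persists. Finally, a decomposition whose projections preserve a thick subcategory descends to the quotient.

**4.4.2.** We define the *loop category*
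$$\mathcal Q=\varprojlim_n\mathcal Q_n,\qquad\mathcal Q_n=\operatorname{MF}(\mathcal C_n^c),\qquad K(\mathcal Q)=\varprojlim_nK_0(\mathcal Q_n).$$
Without a potential, we take $\mathcal Q_n=\mathcal C_n^c$ instead. Let $\mathsf D$ denote $\operatorname{MF}(D(Y))$ or $D(Y)$, respectively.

The functors $z^d,q,L$ are autoequivalences of $\mathcal Q$. By Theorem 2, the functor $\iota_s:\mathsf D\to\mathcal Q$ is fully faithful, and the $z^dq^k\iota_s\mathsf D$ form a *complete* semiorthogonal decomposition. This means that those with $\langle\theta,d\rangle<n$ decompose $\mathcal Q_n$, while the others vanish in $\mathcal Q_n$. So every alcove gives an isomorphism
$$\iota_s:\ K_0(\mathsf D)[q^{\pm1}]((z))\xrightarrow{\ \sim\ }K(\mathcal Q).\tag{11}$$

### 4.5 Wall-crossing

For two alcoves $s$ and $s'$, define exact endofunctors of $\mathsf D$, and their generating series, by
$$\mathcal B_{s,s'}^{d,k}=\operatorname{gr}^s_{d,k}\circ\,\iota_{s'},\qquad B_{s,s'}=\sum z^dq^k\,[\mathcal B^{d,k}_{s,s'}].$$
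Thus $B_{s,s'}=\iota_s^{-1}\iota_{s'}$ is the transition matrix between two of the isomorphisms (11).

**Theorem 3.**

(a) *We have $\mathcal B^{0,0}_{s,s'}=\mathrm{id}$. The other components vanish unless $\langle\theta,d\rangle>0$.*

(b) *If $s_0$ lies in the closures of both alcoves, then $\mathcal B^{d,k}_{s,s'}=0$ unless $k+\langle s_0,d\rangle=0$.*

(c) *For any three alcoves, $\mathcal B_{s,s''}^{d,k}$ has a functorial filtration, finite on each object, with quotients*
$$\mathcal B_{s,s'}^{d_1,k_1}\circ\mathcal B_{s',s''}^{d_2,k_2},\qquad(d_1,k_1)+(d_2,k_2)=(d,k).$$

(d) *We have $L\,\iota_s\cong\iota_{s-L}\,L$. Hence $B_{s-L,s'-L}(z)\,L=L\,B_{s,s'}(q^Lz)$.*

*Proof.* The functors with a potential are induced by those without, so we may omit the potential.

In $\mathcal C_1$, both $\iota_s$ and $\iota_{s'}$ equal $p_{0*}\mathrm{ev}^*$. This proves (a).

For (b), let $\mathcal F=\iota_{s'}E$ be a nonzero object of $\mathcal C^c_n$. Move $s$ within its alcove so close to $s_0$ that, on the finitely many components of $\mathcal F$, the order by $\varepsilon_s$ refines the order by $\varepsilon_{s_0}$. There are nonzero maps from the lowest component to $\mathcal F$, and from $\mathcal F$ to the highest component. Both windows lie in $\mathbb W_{s_0}$, so (10) applies at $s_0$. It gives $\varepsilon_{s_0}\ge0$ on the lowest component and $\varepsilon_{s_0}\le0$ on the highest. Hence $\varepsilon_{s_0}=0$ on all components.

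For (c), filter $\iota_{s''}E$ by its components in the decomposition for $s'$, and apply $\operatorname{gr}^s_{d,k}$. Part (d) follows from (4) and the equality $L\otimes\mathbb W_s=\mathbb W_{s-L}$. ∎

Suppose that the two alcoves are adjacent along a wall $w=\{\langle\cdot,\alpha\rangle=c\}$. Apply (b) to all points of their common face. It shows that $(d,k)$ is a rational multiple of $(\alpha,-c)$.

Now group the pieces of each decomposition into blocks, according to the value of $\varepsilon_{s_0}$ at a very general point $s_0$ of the face. The two decompositions have the same blocks, and within each block their orders are opposite. In this sense, crossing a wall is a mutation.

### 4.6 Change of stability

The category $\mathcal C^c$, its linear structure over $D(\mathbb A^1)$, and its subcategories $\langle\mathbb W_s\rangle$ do not involve $\theta$. The next theorem shows that each $\theta$ selects a completion of this one category.

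**Theorem 4.** *The restriction $\mathcal C^c\to\varprojlim_n\mathcal C^c_n$ is fully faithful.*

*Proof.* The objects $z^dq^k\langle U\rangle$, for representations $U$, generate $\mathcal C^c$ as a thick subcategory. So it suffices to show that the lowest cohomological degree of
$$\operatorname{Hom}_{\mathcal C}\big(\langle U\rangle,\ \Gamma_{\ge n}z^dq^k\langle U'\rangle\big)$$
tends to infinity with $n$.

By Proposition 1, this complex is filtered by the local cohomology of bundles on $S_\lambda$ along $\{\operatorname{ord}\gamma_1\ge n\}$, shifted by $[-r_\lambda-b]$. Let $c_{\lambda,n}$ be the codimension of this locus in $V_O\cap V^\lambda$. The corresponding terms lie in degrees at least $r_\lambda+c_{\lambda,n}$.

The number $r_\lambda=\sum_{\beta\in N}|\langle\beta,\lambda\rangle|$ is nonnegative and tends to infinity with $\lambda$. It remains to check that $c_{\lambda,n}\to\infty$ for each fixed $\lambda$.

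Take a nonzero $f_i$, of degree $D$, and choose coordinates in which it is monic in one coordinate $y$. Fix the other coordinates of an arc. Then $\operatorname{val}f_i\ge n$ forces $y(t)$ to agree, to order $n/D$, with one of the $D$ roots. So $\{\operatorname{ord}\ge n\}$ has codimension at least $n/D$ in $V_O$. Since $V_O\cap V^\lambda$ has finite codimension in $V_O$, the claim follows. ∎

## 5 Nakajima varieties

### 5.1 Reduction to the zero fibre of the moment map

**5.1.1.** Let $N$ be the space of framed representations, of dimension $\mathsf v$, of an arbitrary quiver, and let $G=\prod GL(\mathsf v_i)$. Let $\mathsf T_0$ be the torus of [OS, §4.1], acting on the framings, the edges and the cotangent directions. It contains the homotheties of $T^*N$. Denote the moment map by $\mu:T^*N\to\mathfrak m$, where $\mathfrak m=\hbar^{-1}\mathfrak g^\vee$.

After a perturbation of $\theta$ which does not change the variety, we have $\langle\theta,\alpha\rangle\ne0$ for all $0<\alpha\le\mathsf v$. The Nakajima variety is the zero locus
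$$i:X\hookrightarrow X'=(T^*N)^{ss}/G$$
of the regular section $\mu$. Put
$$V=T^*N\oplus\mathfrak m^\vee,\qquad W(x,\phi)=\langle\phi,\mu(x)\rangle,\qquad\mathsf T=\mathsf T_0\times\mathbb C^\times_\xi,$$
where $\mathbb C_\xi^\times$ scales $\phi$.

The assumptions of Sections 2 and 4 hold. Indeed, semistable framed representations are stable and have no automorphisms. Moreover, the normal to a hyperplane spanned by weights of $V$ is, up to sign, a vector of zeros and ones, whose degree satisfies $0<\alpha\le\mathsf v$.

As walls we take all hyperplanes $\langle s,\alpha\rangle\in\mathbb Z$ with $0<\alpha\le\mathsf v$. This refines the arrangement of [OS], and we set $\mathbf B_w=1$ on the additional walls. Let $\nabla$ be the alcove which contains $-\epsilon\theta$ for all small $\epsilon>0$.

**5.1.2.** Let $Y^\circ\subset Y$ be the open subset which is the total space of $\mathfrak m^\vee$ over $X'$. Let $\kappa:X'\to Y$ be its zero section.

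At a critical point of $W$, the element $\phi$ is an endomorphism of $x$. It therefore preserves the Harder–Narasimhan filtration of $x$. So if $x$ is unstable, then $(x,\phi)$ is unstable, and all critical points in $Y$ lie in $Y^\circ$.

Locality of singularity categories [Or] and Knörrer periodicity [Is, Hi] give an equivalence
$$D(X)\cong\operatorname{MF}(D(Y)),$$
with $\mathsf T_0$-equivariance on the left; see also [HLS, §5]. It sends $E$ to the direct image of its pullback to $X\times_{X'}Y^\circ$. Thus $\mathsf D=D(X)$.

If $F\in D(W^{-1}(0))$ corresponds to $E\in D(X)$, and $[F]$ is its class in $K(Y)$, then
$$i_*[E]=\kappa^*[F]\big|_{\xi=1}.\tag{12}$$
To see this, note that for perfect $F$ the class $\kappa^*[F]$ is divisible by $1-\xi$. So the right side factors through the singularity category. On the objects just described, the identity is clear.

**5.1.3.** Let $\mathsf K$ be $K(X)$ tensored with the fraction field of the representation ring of $\mathsf T_0$. By the decomposition of the diagonal due to McGerty and Nevins [MN], tautological classes span $\mathsf K$, and the pairing $\chi(X,a\otimes b)$ on $\mathsf K$ is nondegenerate. We denote the transpose for this pairing by $(\cdot)^t$.

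For tautological $f$ we have $\chi(X,af)=\chi(X',f\cdot i_*a)$. Hence $i_*$ is injective on $\mathsf K$.

The costalks induce functors $\mathcal Q\to D(X)$, and so a map
$$\mathcal V=(\Phi|_{X,\,\xi=1})^{-1}\sigma:\ K(\mathcal Q)\to\mathsf K((q))((z)).$$
For an $\mathcal O_0$-module $F$ in $D(V/G)$, Theorem 1 and (12) give
$$i_*\mathcal V\langle F\rangle=\kappa^*\mathsf V^Y(F)\big|_{\xi=1}.\tag{13}$$

### 5.2 Quasimaps to $X$

**5.2.1.** Let $T^{1/2}=N-\mathfrak g$. We count quasimaps to $X$ with the sheaf
$$\mathcal O^{\mathrm{vir}}\otimes\det R\Gamma(T^{1/2}(-\infty))^{-1}.$$
By Serre duality, it agrees with the symmetrized sheaf $\mathcal O^{\mathrm{vir}}\otimes(\mathcal K_{\mathrm{vir}}\det T^{1/2}_\infty/\det T_0^{1/2})^{1/2}$ of [Ok1, §6.1] up to the factor $\hbar^{(\operatorname{rk}T^{1/2}-\deg T^{1/2})/2}$. We discard the constant part of this factor. We absorb the rest into $z$, together with the sign used in [OS].

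Let $\mathsf V^X(f)$ be the resulting vertex function with descendent $f$. Let $\mathbf J=1+O(z)$ be the capping operator, which counts quasimaps relative to $0$ and nonsingular at $\infty$. Its transpose $\mathbf J^t$ takes an insertion at $0$ to a class at $\infty$. We need three facts from [Ok1, §§7.1, 7.4, 8.1].

1. The operator $\mathbf M_L$ is defined by $\mathbf J(q^Lz)\,L=\mathbf M_L(z)\,\mathbf J(z)$.
2. Coefficientwise in $z$, the operator $\mathbf J$ tends to $1$ as $q\to0$ and is bounded as $q\to\infty$. (In the localization formula, $q$ occurs only in the node factor $(1-q^{-1}\psi)^{-1}$.)
3. We have $\mathsf V^X(f)\in\mathbf J^t\big(\mathsf K[q^{\pm1}]((z))\big)$. (The argument of $\mathbf J^t$ is the capped vertex multiplied by the inverse of the gluing matrix. By properness, the coefficients of both are Laurent polynomials in $q$.)

**5.2.2.** Let $\mathcal K$ be the Koszul complex of $\mu$ on $V/G$. In it, $W$ is the boundary of $\phi$, so $\mathcal K$ is an $\mathcal O_0$-module. It corresponds to $\mathcal O_X\in D(X)$.

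**Proposition 4.** *For every representation $f$ of $G$ we have $\mathcal V\langle f\otimes\mathcal K\rangle=\mathsf V^X(f)$.*

*Proof.* By (13), it suffices to prove
$$\kappa^*\mathsf V^Y\big(f\,\mathsf\Lambda(\mathfrak m^\vee)\big)=i_*\mathsf V^X(f)$$
at $\xi=1$. We compare the terms of each $\lambda$.

Let $Z'_\lambda$ be the analog of $Z_\lambda$ for $X'$. Over $Y^\circ$, the variety $Z_\lambda$ is the total space of the subbundle $(\mathfrak m^\vee)^{\lambda\le0}\subset\mathfrak m^\vee$ over $Z'_\lambda$. Restriction by $\kappa$ therefore produces the Koszul class of the quotient $(\mathfrak m^\vee)^{\lambda>0}$. Altogether, the summand $\mathfrak m^\vee\subset V$ contributes to (7) the factor $\mathsf\Lambda(-\mathsf E^\vee)$, where
$$\mathsf E=A^+_\lambda(\mathfrak m^\vee)-A^-_\lambda(\mathfrak m^\vee)-(\mathfrak m^\vee)^{\lambda>0}=R\Gamma(\mathfrak m^\vee(-\infty)).$$

The rank of $\mathsf E$ is $0$. Hence $\mathsf\Lambda(-\mathsf E^\vee)=\det\mathsf E\cdot\mathsf\Lambda(-\mathsf E)$, and $\det\mathsf E=\det R\Gamma(\mathfrak g(-\infty))$. Since $\omega_{\mathbb P^1}=\mathcal O(-0-\infty)$ equivariantly, Serre duality gives
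$$\mathfrak m^\vee|_0-\mathsf E=R\Gamma(\mathfrak m)^\vee .$$
So, together with the insertion $\mathsf\Lambda(\mathfrak m^\vee|_0)$, the factor is
$$\det R\Gamma(\mathfrak g(-\infty))\cdot\mathsf\Lambda\big(R\Gamma(\mathfrak m)^\vee\big).$$
No class of $q$-weight zero was inverted in this computation.

The determinant changes the twist from $N$ to $T^{1/2}$. The second factor is the contribution of the moment map equations to the localization formula for $X$. Its fixed part is the direct image to $Z'_\lambda$ of the virtual structure sheaf of the fixed locus. ∎

### 5.3 Identification with the dynamical groupoid

Besides (2), we use two properties of the operators $\mathbf B_w$ from [OS, §5]. First, for $w=\{\langle\cdot,\alpha\rangle=c\}$, the expansion of $\mathbf B_w$ in effective degrees has constant term $1$. Its other monomials $z^dq^k$ have $(d,k)$ proportional to $(\alpha,-c)$. Second,
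$$L\,\mathbf B_w(q^{-L}z)=\mathbf B_{w+L}(z)\,L.\tag{14}$$

**Theorem 5.** *Let $X$ be a Nakajima variety, and let $\mathcal Q$ be its loop category.*

(a) *For every alcove $s$, the functor $\iota_s:D(X)\to\mathcal Q$ is fully faithful. The subcategories $z^dq^k\iota_sD(X)$, ordered by $k+\langle s,d\rangle$, form a complete semiorthogonal decomposition. A line bundle $L$ carries the decomposition for $s$ to the decomposition for $s-L$.*

(b) *Identify the localized group $K(\mathcal Q)$ with $\mathsf K[q^{\pm1}]((z))$ by means of $\iota_\nabla$. Then $\mathcal V=\mathbf J^t$, and the autoequivalence $L$ acts by*
$$a(z)\longmapsto\mathbf M_L^t(z)\,a(q^Lz).$$

(c) *Let $s$ and $s'$ be adjacent along a wall $w$, with $\theta$ pointing from the side of $s'$ to the side of $s$. Then the two decompositions differ by a mutation, and $B^t_{s,s'}$ equals $\mathbf B_w$ up to a scalar series.*

The transposes reflect the usual duality between an equation and its module. By (b), a linear form on $K(\mathcal Q)$ intertwines each $L$ with the shift $z\mapsto q^Lz$ exactly when it solves (1).

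*Proof.* Part (a), and the statement about mutation in (c), follow from 4.4, 4.5 and 5.1.2.

*Step 1: the image of $\mathcal V$.* Choose tautological classes $f_j$ which form a basis of $\mathsf K$. Restriction to $\mathcal Q_1$ shows that
$$\langle f_j\otimes\mathcal K\rangle=\iota_\nabla\big(f_j+\text{terms with }\langle\theta,d\rangle>0\big).$$
So these classes form a basis of $\mathsf K[q^{\pm1}]((z))$ over the scalar series. Proposition 4 and fact 3 now give, for each $a\in K(X)$,
$$\mathcal V(\iota_\nabla a)=\mathbf J^t\,c(a),\qquad c(a)\in\mathsf K[q^{\pm1}]((z)).\tag{15}$$

*Step 2: asymptotics in $q$.* Represent $a$ by an $\mathcal O_0$-module $F$ in $\mathbb W_\nabla$. Every weight $\chi$ of the class of $F$ lies in the interior of $\Pi+\epsilon\theta$, for all small $\epsilon>0$. By (13), we can compute $\mathcal V(\iota_\nabla a)$ from (7). The term $\lambda=0$ gives $a$.

Now let $\lambda\neq0$ contribute, so that $-\langle\theta,\lambda\rangle>0$ by (6). Its term is a rational function of $q$. By Lemma 4, its order at $q=0$ is greater than $-\epsilon\langle\theta,\lambda\rangle$, which is positive.

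As $q\to\infty$, the factor $\mathsf\Lambda((A^+_\lambda)^\vee)$ tends to $1$. The factor $\mathsf\Lambda((A_\lambda^-)^\vee)$ has degree $\sum\frac12(m^2-|m|)$, in the notation of Lemma 4. Adding the weights of $\mathcal D$ and of $\chi$, we see that the degree of the term is at most the maximum over $\chi$ of
$$\sum\min(m,0)-\langle\chi,\lambda\rangle=\min_\Pi\langle\,\cdot\,,\lambda\rangle-\langle\chi,\lambda\rangle<-\epsilon\langle\theta,\lambda\rangle .$$
Letting $\epsilon\to0$ shows that the degree is at most $0$.

The map $i_*$ is injective and independent of $q$. Therefore $\mathcal V(\iota_\nabla a)$ tends to $a$ as $q\to0$ and is bounded as $q\to\infty$.

*Step 3: rigidity.* By (15) and fact 2, the series $c(a)$ has the same two properties. Its coefficients are Laurent polynomials in $q$, so $c(a)=a$. This proves $\mathcal V=\mathbf J^t$.

By (4), the functor $L$ acts as $a(z)\mapsto\mathbf N_L(z)\,a(q^Lz)$ for some matrix $\mathbf N_L$. From (8) and fact 1 we get
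$$\mathbf J^t(z)\,\mathbf N_L(z)=L\,\mathbf J^t(q^Lz)=\mathbf J^t(z)\,\mathbf M^t_L(z).$$
This proves (b).

*Step 4: the individual walls.* Let $C$ be the chamber of $\theta$ in the arrangement of linear hyperplanes $\langle\cdot,\alpha\rangle=0$. Take $L\in C\cap\operatorname{Pic}$ and $s\in\nabla$ such that the segment $s-xL$, $0\le x\le1$, meets the walls one at a time. Let $\nabla=s_0,s_1,\dots,s_m=\nabla-L$ be the alcoves which it visits.

By (b) and Theorem 3(c,d), we have $\mathbf M_L^t=B_{s_0,s_1}\cdots B_{s_{m-1},s_m}L$. Comparison with (2) gives
$$B^t_{s_{m-1},s_m}\cdots B^t_{s_0,s_1}=\mathrm{const}\cdot\mathbf B_{w_m}\cdots\mathbf B_{w_1}.\tag{16}$$

Every nonconstant monomial $z^dq^k$ in (16) has $\langle L,d\rangle>0$. Define its *time* $x$ by the equation $k+\langle s-xL,d\rangle=0$. By Theorem 3(b), and by the first property of $\mathbf B_w$, all nonconstant monomials of the $i$-th factor on either side have the same time. It is the time at which the segment meets $w_i$.

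A series with constant term $1$ has at most one factorization into factors with constant term $1$ and constant time, ordered by time. This follows by induction on $\langle L,d\rangle$. Indeed, the coefficient of $z^dq^k$ in the product is its coefficient in the one factor of the right time, plus products of earlier coefficients.

The scalar series in (16) has such a factorization into scalar series, as one sees by taking its logarithm. Hence the corresponding factors in (16) agree up to scalar series.

After a translation by $\operatorname{Pic}$, every pair of adjacent alcoves lies in $-C$, and it then occurs on a segment of this kind. By (14) and Theorem 3(d), the two families of operators transform in the same way under translations. This proves (c). ∎

## 6 Cotangent bundles of projective spaces

### 6.1 The basic isomorphism

Let $G=\mathbb C^\times$, with basic character $x$. Take $N=\sum_{i=1}^nx/u_i$ and $\theta=x$, so that $X=T^*\mathbb P^{n-1}$. Then $\Pi=[0,n]$, the walls are the integers, and $\mathbb W_\nabla$ is generated by $x,\dots,x^n$.

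Write an arc in $T^*N$ as $(a,b)$, with $a\in N_O$. The locus $a(0)=0$ in the chart $0$ and the locus $b(0)=0$ in the chart $1$ are the same substack of the loop space. So their Koszul resolutions give isomorphic objects of $\mathcal C$, after the twist by $\mathcal D=\prod x/u_i$. In K-theory this reads
$$\Big\langle f(x)\prod_i(x/u_i-1)\Big\rangle=z\,\Big\langle f(qx)\prod_i(1-\hbar x/u_i)\Big\rangle.\tag{17}$$
This is the $q$-hypergeometric equation, and at $q=1$ it is the Bethe equation. Both thus come from an isomorphism of objects.

### 6.2 The difference operator

Here $\mathsf\Lambda(\mathfrak m^\vee)=1-\hbar$ is a scalar. So, by (13) and Theorem 5(b), relation (17) also holds in the localized group $K(\mathcal Q)$.

For $f=x$, it expresses $x^{n+1}$ through $x,\dots,x^n$. This is the mutation across the wall $-1$, and it determines $\mathbf M_x^t$. For $n=2$ we find
$$(1-zq\hbar^2)\,\langle x^3\rangle=(u_1+u_2)(1-zq\hbar)\,\langle x^2\rangle-u_1u_2(1-zq)\,\langle x\rangle .$$
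Hence
$$\operatorname{tr}\mathbf M_x(z/q)=(u_1+u_2)\frac{1-z\hbar}{1-z\hbar^2},\qquad\det\mathbf M_x(z/q)=u_1u_2\frac{1-z}{1-z\hbar^2}.$$
Undo the rescaling of 5.2.1 by $z\mapsto z/\hbar$, and then substitute $\hbar\mapsto\hbar^2$. The results are the trace and the determinant of the matrix for $T^*\mathbb P^1$ in [OS, §6.3].
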